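\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\MM}{\mathbb M}
\newcommand{\T}{\mathcal T}
\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\dcl}{\operatorname{dcl}}
\newcommand{\acl}{\operatorname{acl}}

\begin{document}

\title{Thomas' conjecture for NIP Ramsey structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{reduct; homogeneous structure; Ramsey class; NIP; closed permutation group; definable type; switch}

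\begin{abstract}
Thomas conjectured in 1991 that a countable homogeneous structure in a finite relational language has only finitely many reducts. The conjecture has just been refuted by a structure which is NIP, that is, does not have the independence property, and which has no Ramsey expansion of the same kind. We prove that the conjecture holds for every structure which is both NIP and Ramsey, and for everything interpretable in such a structure. The proof classifies neither the structures nor their reducts. It attaches to each reduct a set of one-point operations, and shows that a finite list of these operations separates any two comparable reducts.
\end{abstract}

\maketitle

\section{Counting the operations of a generic object}

The Seidel switch of graphs and the rotation of posets have a common origin. Each of them gives rise to a closed permutation group containing the automorphism group of a generic object, namely the random graph \cite{Th91} and the random poset \cite{rot,poset}. Such groups correspond to the \emph{reducts} of the object: the structures on the same domain which are first-order definable in it without parameters, counted up to interdefinability. On finite structures both operations can be carried out one point at a time; for rotations this is shown in \cite{rot}.

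Call a countable structure \emph{finitely homogeneous} iff its language is finite and relational and every isomorphism between finite substructures extends to an automorphism. Thomas \cite{Th91} conjectured that a finitely homogeneous structure has only finitely many reducts. Besides the two cases above, the conjecture has been verified for the rational order \cite{Cam} and its expansion by a constant \cite{JZ}, the random hypergraphs \cite{Th96}, the random ordered graph \cite{BPP}, generic sets with several linear orders \cite{LP,Si22}, certain trees \cite{BJP,BBPP}, and classes of structures of slow growth \cite{Bod24,Bod26}. All of these results start from an explicit description of the structures concerned. In full generality the conjecture fails, as Carnevale, Feller, Karl and Pinsker have shown, building on a construction of Bodirsky, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BHK}.

\begin{theorem}[from \cite{CFKP}]\label{counter}
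There is a finitely homogeneous structure with $2^{\aleph_0}$ reducts. It has no precompact homogeneous Ramsey expansion.
\end{theorem}

A homogeneous structure is \emph{Ramsey} iff its finite substructures have the Ramsey property for colourings of embeddings. This is the hypothesis behind the standard method for classifying reducts \cite{BP}, and Theorem~\ref{counter} leaves the conjecture open for Ramsey structures. A finitely homogeneous structure is \emph{NIP} iff the number of $1$-types over its finite subsets is bounded by a polynomial in their size. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ be a finitely homogeneous structure which is Ramsey and NIP. Then only finitely many closed subgroups of $\sym(M)$ contain $\aut(M)$. More generally, every structure interpretable in $M$ with parameters has only finitely many reducts.
\end{theorem}

Nothing is assumed about arity, primitivity, rank or imaginaries. The theorem applies, for instance, to the rational order, to the generic set with $n$ linear orders, and to the convexly ordered leaves of the generic binary tree (see \cite{Bo15} for their Ramsey property). Via \cite{La} it also covers all stable finitely homogeneous structures.

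The Ramsey hypothesis cannot be omitted, because the structure of Theorem~\ref{counter} is NIP. Indeed, its elements consist of a bit and a leaf in each of two trees. The type of an element over a finite set is given by the bit, by a nearest leaf in each tree, and by the positions of four rationals among polynomially many. On the other hand, we do not settle the conjecture for all Ramsey structures. In particular, the random graph and the random poset have the independence property and are not covered.

In Section~\ref{sect:types} we replace the parameters of a definable object by indiscernible sequences, one parameter after the other, and we bound the number of sequences by counting types. Section~\ref{sect:profinite} applies this to actions of $\aut(M)$ on profinite groups. This is the step which excludes the parity phenomenon behind Theorem~\ref{counter}. Related uses of extreme amenability and of iterated differences occur in the study of permutation modules \cite{Ev,YBK}. In Section~\ref{sect:switches} we introduce \emph{switches}, which are operations attached to one-point extensions of $M$, and prove that finitely many of them distinguish any two comparable reducts. Switches are a variant of the canonical functions of \cite{BP,BPT}. The proof of Theorem~\ref{main} is completed in Section~\ref{sect:reducts}.

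\section{Notation}

From now on $M$ is an infinite finitely homogeneous structure which is Ramsey and NIP, $G=\aut(M)$, and $k\geq 2$ bounds the arities of its relations. Thus $M$ is $\omega$-categorical and has quantifier elimination, and the type of a tuple over any set is determined by the types of its $k$-subtuples (in which entries may be repeated). We write $S_n(B)$ for the space of $n$-types over $B$, and $S_n=S_n(\emptyset)$. The pointwise stabilizer of a set $B$ is $G_B$, the stabilizer of a point $e$ in any action is $G_e$, and $[N]=\{1,\dots,N\}$. We fix an elementary extension $\MM$ of $M$ all of whose reducts are $\aleph_1$-saturated and strongly $\aleph_1$-homogeneous.

We use the following known facts.
\begin{itemize}
\item[(R)] Every continuous action of an open subgroup of $G$ on a non-empty compact Hausdorff space has a fixed point \cite{KPT,BPT}. In particular, finite orbits of such a subgroup, in an action with open stabilizers, are singletons.
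\item[(N1)] For every $n$ there is $d$ such that $|S_n(B)|\leq(|B|+2)^d$ for all finite $B$.
\item[(N2)] For every formula $\varphi(x,y)$ there is a bound on the number of changes of the truth value of $\varphi(c_q,b)$ along an indiscernible sequence $(c_q)$, independent of the sequence and of $b$.
\item[(N3)] Two global $B$-invariant types whose Morley sequences over $B$ have the same type over $B$ are equal.
\item[(S)] In any group action, a finite set of points with infinite orbits can be moved off any given finite set (the separation lemma \cite{Ne}).
\end{itemize}
Item (N1) follows from the Sauer--Shelah lemma and quantifier elimination. For (N2) and (N3) see \cite[Chapter 2]{Si15}. Naming a finite set $B$ of constants preserves our hypotheses: use the orbits of $G_B$ on $M^k$ as relations.

A \emph{supergroup} is a closed group $H$ with $G\leq H\leq\sym(M)$. The $H$-invariant relations are definable in $M$, so they define a reduct $\MM_H$ of $\MM$. The terms \emph{$H$-type}, \emph{$H$-definable} and \emph{$H$-elementary} refer to this reduct. An \emph{$H$-imaginary} is a class of an equivalence relation on some $\MM^n$ which is $H$-definable without parameters, and the tuples in the class \emph{represent} it. By $\dcl_H(B)$ and $\acl_H(B)$ we denote the sets of $H$-imaginaries which are definable, respectively algebraic, over $B$ in $\MM_H$. If $H\leq K$, then $K$-imaginaries are $H$-imaginaries. For finite $B\subseteq\MM$, moving $B$ into $M$ and using (R) gives
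\begin{equation}\label{rigid}
\acl_H(B)\subseteq\dcl_G(B).
\end{equation}

\section{Definable types}\label{sect:types}

\subsection{Objects and supports}

By an \emph{object} we mean a point $e$ of a set on which $G$ acts such that $G_e$ is open. A finite set $B\subseteq M$ \emph{supports} $e$ iff $G_B\leq G_e$. Let $\T_n$ be the set of objects in $S_n(M)$. By $\omega$-categoricity, a type over $M$ is supported by $B$ iff it is definable over $B$. So $\T_n$ is the set of definable $n$-types.

Every $z\in\T_k$ has a unique global extension with the same definition. Let $\hat z\in\T_{k^2}$ be the type over $M$ of the first $k$ terms of a Morley sequence of this extension. The map $z\mapsto\hat z$ commutes with the action of $G$.

\begin{lemma}\label{basic}
The following hold.
\begin{enumerate}
\item Every non-empty closed subset of $S_n(M)$ which is invariant under an open subgroup of $G$ contains a definable type.
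\item Every open subgroup $U$ of $G$ is the intersection of the stabilizers of those types in $\T_k$ which it fixes.
\item If $B$ supports $z,z'\in\T_k$, and $\hat z$ and $\hat z'$ agree over $B$, then $z=z'$. Hence there is $d$ such that every finite $B$ supports at most $(|B|+2)^d$ elements of $\T_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is an instance of (R).

Item (2) is the usual coding of imaginaries by definable types, as in \cite{Hr}. Choose a tuple $a$ with $G_a\leq U$. The set $Ua$ is definable over $a$, so by (R) some type $q$ containing it is fixed by $U$. If $g\in G$ fixes $q$, then $gUa$ meets $Ua$, whence $g\in UG_aU=U$. Thus $U=G_q$, and $G_q$ is the intersection of the stabilizers of the $k$-subtypes of $q$.

As the relations have arity at most $k$, the restriction of $\hat z$ to $B$ determines the type over $B$ of the whole Morley sequence. So (3) follows from (N3) and (N1).
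\end{proof}

\subsection{Trading parameters for rows}

Write $\Sigma_j=\aut(\Q,<)^j$.

\begin{definition}
Let $X\subseteq M$ be finite. A \emph{grid of width $j\geq0$ over $X$} is a family $F=(a_{i,q})_{i\in[j],\,q\in\Q}$ in $M$ whose rows are mutually indiscernible over $X$: for every $\sigma\in\Sigma_j$ the family $(a_{i,\sigma_i(q)})$ has the same type over $X$ as $F$. For $P\subseteq\Q$ let $F_P$ be the subfamily with $q\in P$. An element $g\in G_X$ \emph{induces $\sigma$ on $P$} iff $ga_{i,q}=a_{i,\sigma_i(q)}$ for all $i\in[j]$ and $q\in P$.

The pair $(F,X)$ \emph{carries} an object $e$ iff there is a finite set $P\supseteq\{0,1\}$ such that $ge=e$ whenever $g\in G_X$ induces on $P$ some $\sigma$ all of whose components fix $0$ and $1$.
\end{definition}

The set $P$ can always be enlarged, and $F_P\cup X$ supports $e$. For $j=0$ the definition just says that $X$ supports $e$.

Suppose that $(F,X)$ carries $e$. For $\sigma\in\Sigma_j$ put $e^\sigma=ge$, where $g\in G_X$ induces $\sigma$ on $P$. This does not depend on the choice of $g$, and it depends on $\sigma$ only through the values $\sigma_i(0)$ and $\sigma_i(1)$. Given $\tau\in\Sigma_j$ and finitely many $\sigma\in\Sigma_j$, any $g\in G_X$ inducing $\tau$ on a large enough finite set satisfies
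\begin{equation}\label{equiv}
ge^\sigma=e^{\tau\sigma}
\end{equation}
for all these $\sigma$. For $t\in\Z^j$ we write $e_t$ for $e^\sigma$, where $\sigma_i(q)=q+2t_i$. Observe that the $N^j$ objects $e_t$ with $t\in[N]^j$ have a common support of size $O(N)$.

\begin{lemma}\label{trade}
Let $(F,X)$ carry $e$, where $F$ has width $j$. Let $c\in X$ and $X'=X\setminus\{c\}$. Then either $(F,X')$ carries $e$, with the same objects $e_t$, or there is a grid $F^+$ of width $j+1$ over $X'$ with the following properties.
\begin{enumerate}
\item The pair $(F^+,X')$ carries $e$, and for $(\sigma,\rho)\in\Sigma_j\times\Sigma_1$ the object $e^{(\sigma,\rho)}$ depends on $\rho$ only through $q=\rho(0)$. When $\sigma$ is the translation by $2t$, we denote it by $e_t(q)$.
\item For each $q$, every finite subfamily of $(e_t(q))_{t\in\Z^j}$ is the image of the corresponding subfamily of $(e_t)_{t\in\Z^j}$ under an element of $G$.
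\item $e_0(0)\neq e_0(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P$ witness that $(F,X)$ carries $e$. Assume first that a finite subset of $F\cup X'$ supports $e$. Enlarging $P$, we may take this subset to be $F_P\cup X'$. If $g\in G_{X'}$ induces $\sigma$ on $P$, then so does some $g'\in G_X$, and $ge=g'e$. This gives the first alternative.

Now assume that no finite subset of $F\cup X'$ supports $e$. By \eqref{equiv} the same is true of every $e^\sigma$. Let $\Phi$ be the finite set of types over $X'$ of the tuples $(F_P,c,gc)$, where $g$ fixes $F_P\cup X'$ pointwise and $ge\neq e$. Consider the following conditions on a family $F'=(a'_{i,q})_{i\in[j],\,q\in\Q}$ and a sequence $(c_q)_{q\in\Q}$.
\begin{itemize}
\item[(a)] For all $q$, the family $(F',c_q)$ has the same type over $X'$ as $(F,c)$.
\item[(b)] For all $\sigma\in\Sigma_j$ and $q<q'$, the type of $\big((a'_{i,\sigma_i(r)})_{i\in[j],\,r\in P},c_q,c_{q'}\big)$ over $X'$ belongs to $\Phi$.
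\end{itemize}

We claim that they are finitely satisfiable. Let $P'\subseteq\Q$ be finite and $D=F_{P'}\cup X'$. There are finitely many objects $e^\sigma$ with $\sigma_i(P)\subseteq P'$ for all $i$. None of them is fixed by $G_D$, so by (R) their $G_D$-orbits are infinite. By (S) there are $g_1,g_2,\ldots\in G_D$ such that $g_se^\sigma\neq g_{s'}e^\sigma$ for all these $\sigma$ and all $s\neq s'$. Then $F$ and the sequence $g_1c,g_2c,\dots$ satisfy the conditions as far as they concern $P'$. For (b), let $u\in G_X$ induce $\sigma$ on $P$. The tuple in question is the image under $g_su$ of $(F_P,c,gc)$, where $g=u^{-1}g_s^{-1}g_{s'}u$. This $g$ fixes $F_P\cup X'$ and moves $e$.

The conditions are invariant under $\Sigma_{j+1}$. By Ramsey's theorem and compactness they therefore have a solution $F^+=(F',(c_q))$ whose rows are mutually indiscernible over $X'$. Since $M$ is $\omega$-saturated, by (a) we can find it inside $M$ with $F'_P=F_P$ and $c_0=c$. For every finite $P'\supseteq P$, some element of $G_X$ maps $F_{P'}$ to $F'_{P'}$, and this element fixes $e$. Hence $(F',X)$ carries $e$. This gives (1), and together with \eqref{equiv} it gives (2). Item (3) follows from (b).
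\end{proof}

\subsection{Counting definable types}

\begin{lemma}\label{pattern}
For every $j$ there is $m$ such that each pair $(F,\emptyset)$ of width $j$ carries at most $m$ types from $\T_k$, and all types from $\T_k$ carried by such pairs lie in at most $m$ orbits of $G$.
\end{lemma}

\begin{proof}
Let $P_0$ consist of $0$, $1$ and $k$ points from each of the three open intervals into which $0$ and $1$ cut $\Q$. If $(F,\emptyset)$ carries $z\in\T_k$, let $w$ realize $\hat z$, and call $\tp(F_{P_0},w)$ the \emph{pattern} of $(F,z)$. The number of patterns is bounded by some $m$ depending on $j$ only.

The type of $(F,w)$ is invariant under those $\sigma\in\Sigma_j$ whose components fix $0$ and $1$, and any $k$ entries of $F$ can be moved into $F_{P_0}$ by such a $\sigma$. So the pattern determines $\tp(F,w)$. Suppose that $(F,z)$ and $(F',z')$ have the same pattern. Choose a finite $P$ such that $F_P$ supports $z$ and $F'_P$ supports $z'$, and choose $g\in G$ mapping $F_P$ to $F'_P$. Lemma~\ref{basic}(3), applied over $F'_P$, gives $gz=z'$. When $F=F'$ we can take the identity for $g$.
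\end{proof}

\begin{proposition}\label{orbits}
The group $G$ has finitely many orbits on every finite product of the sets $\T_n$. For every $n$ there is $d$ such that $G_B$ has at most $(|B|+2)^d$ orbits on $\T_n$ for all finite $B$.
\end{proposition}

\begin{proof}
Let $z\in\T_k$. Consider the pairs $(F,X)$ carrying $z$ for which $z_t\neq z_{t'}$ whenever $t$ and $t'$ differ in exactly one coordinate. There is such a pair of width $0$. By Lemma~\ref{trade} and \eqref{equiv}, we can remove the elements of $X$ one by one. So there is such a pair with $X=\emptyset$; let $j$ be its width.

All the $z_t$ are distinct. Indeed, suppose that $z_t=z_{t'}$ and $t_i<t'_i$, and obtain $t''$ from $t'$ by adding $1$ to the $i$-th coordinate. By \eqref{equiv} we get $z_t=z_{t''}$, and so $z_{t'}=z_{t''}$, a contradiction. Thus a set of size $O(N)$ supports $N^j$ types, and $j$ is at most the exponent in Lemma~\ref{basic}(3). By Lemma~\ref{pattern} there are finitely many orbits on $\T_k$.

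It follows that the types in $\T_k$ have supports of bounded size. So each power of $\T_k$ is a finite union of equivariant images of orbits of tuples from $M$. The same is true of a finite product of the sets $\T_n$, as it embeds equivariantly into such a power. The second statement now follows from (N1).
\end{proof}

\begin{corollary}\label{bounded}
For every $d$ there is a finite set $A\subseteq M$ such that whenever an object $e$ is carried by a pair $(F,\emptyset)$ of width at most $d$, the set $A$ supports $ge$ for some $g\in G$.
\end{corollary}

\begin{proof}
Every type fixed by $G_e$ is carried by $(F,\emptyset)$. By Lemmas~\ref{basic}(2) and~\ref{pattern}, the group $G_e$ is the stabilizer of a tuple of bounded length from $\T_k$. By Proposition~\ref{orbits} these tuples form finitely many orbits. Let $A$ support one tuple from each.
\end{proof}

\section{Profinite groups}\label{sect:profinite}

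The next theorem will be applied to Galois groups of reducts. We write $\Lambda^U$ for the set of points of $\Lambda$ fixed by $U$.

\begin{theorem}\label{profinite}
For every $d$ there is a finite set $A\subseteq M$ with the following property. Let $G$ act continuously by automorphisms on a profinite group $\Lambda$, and suppose that
$$|\Lambda^{G_B}|\leq 2^{(|B|+2)^d}\quad\text{for all finite }B\subseteq M.$$
Then no proper closed $G$-invariant subgroup of $\Lambda$ contains $\Lambda^{G_A}$.
\end{theorem}

\begin{proof}
Take $A$ from Corollary~\ref{bounded}, and let $\Delta$ be a proper closed invariant subgroup. The group $G$ acts on the left cosets of $\Delta$. By (R), if a coset $e$ is an object, then $G_e$ fixes an element of $e$. So it suffices to find a coset $e\neq\Delta$ which is carried by a pair $(F,\emptyset)$ of width at most $d$.

Call a triple $(F,X,e)$, with $F$ of width $j$, \emph{good} iff $(F,X)$ carries the coset $e\neq\Delta$ and the following holds.
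\begin{itemize}
\item[(D)] For every open subgroup $W\geq\Delta$ of $\Lambda$ there is $b$ such that for all $g\in G$, each axis-parallel line in $\Z^j$ contains at most $b$ points $t$ with $e_t\not\subseteq g(W)$.
\end{itemize}
A non-empty clopen subset of $\Lambda\setminus\Delta$ has an open stabilizer, so by (R) it contains an object. Its coset gives a good triple of width $0$.

At first we show that there is a good triple with $X=\emptyset$. Let $(F,X,e)$ be good, let $c\in X$, and apply Lemma~\ref{trade}. In the first alternative $(F,X',e)$ is good. In the second alternative choose $\lambda\in e$ fixed by $G_e$. The map $ge\mapsto g\lambda$ is well defined, and we let $\lambda_t(q)\in e_t(q)$ be the image of $e_t(q)$. Put
$$\mu=\lambda_0(0)^{-1}\lambda_0(1).$$
By Lemma~\ref{trade}(3) we have $\mu\notin\Delta$. By Lemma~\ref{trade}(1), if $P$ witnesses that $(F^+,X')$ carries $e$, then $P\cup(P+1)$ witnesses that it carries $\mu$, and
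$$\mu_{(t,s)}=\lambda_t(2s)^{-1}\lambda_t(2s+1)\qquad(t\in\Z^j,\ s\in\Z).$$

We check (D) for $(F^+,X',\mu\Delta)$. Along a line on which $s$ is constant, each of the two factors lies in $g(W)$ with at most $b$ exceptions, by Lemma~\ref{trade}(2). So their product has at most $2b$ exceptions.

Next consider a line on which $t$ is constant. Let $V\leq W$ be an open normal subgroup of $\Lambda$, and let the tuple $v$ support each of the finitely many cosets of $V$. Let $(c_q)$ be the last row of $F^+$, and let $(a,c)$ be a tuple supporting $\lambda$, with $a$ from $X'$ and the other rows. There is a tuple $a'$, independent of $q$, such that $\lambda_t(q)=h\lambda$ for every $h\in G$ which maps $(a,c)$ to $(a',c_q)$. Therefore the coset of $V$ containing $g^{-1}\lambda_t(q)$ is a function of $\tp(a',c_q,gv)$, and this function does not depend on $t$ or $g$. By (N2), the number of changes of this coset as $q$ increases is bounded independently of $t$ and $g$. If it is the same for $q=2s$ and $q=2s+1$, then $\mu_{(t,s)}\in g(V)\leq g(W)$. Hence the new triple is good, and by induction we reach $X=\emptyset$.

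It remains to show that the width $j$ of a good triple $(F,\emptyset,e)$ is at most $d$. Choose $\lambda\in e$ fixed by $G_e$, and an open subgroup $W\geq\Delta$ with $\lambda\notin W$. Let $b$ be as in (D) and let $N>b$. By the product version of Ramsey's theorem there are sets $T_1,\dots,T_j\subseteq\Z$, each consisting of $0$, of $N$ negative and of $N$ positive integers, such that for $t\in T_1\times\dots\times T_j$ the truth of $\lambda_t\in W$ depends only on the signs of the coordinates of $t$. If $t\neq0$ and $\lambda_t\notin W$, then varying a non-zero coordinate of $t$ contradicts (D). So $t=0$ is the only point of this product with $\lambda_t\notin W$.

Using \eqref{equiv} we obtain for every $s\in[N]^j$ a subgroup $W_s$, an image of $W$ under $G$, such that
$$\lambda_t\in W_s\iff t\neq s\qquad(t\in[N]^j).$$
For $S\subseteq[N]^j$ let $\pi_S$ be the product of the $\lambda_t$ with $t\in S$, in any order. Then $\pi_S\in W_s$ iff $s\notin S$. So these $2^{N^j}$ products are distinct. They have a common support of size $O(N)$, and as $N$ was arbitrarily large, $j\leq d$.
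\end{proof}

\section{Switches}\label{sect:switches}

\subsection{Defining switches}

For $p\in\T_1$ we fix a realization $c\in\MM$ and write $Mc$ for $M\cup\{c\}$. A finite tuple $w$ from $\MM$ is \emph{tame} iff $\tp(c,w/M)$ is definable. Adding entries from $Mc$ keeps a tuple tame. By Lemma~\ref{basic}(1) we also have the following.
\begin{itemize}
\item[(T)] If $w$ is tame, then every consistent formula with parameters from $Mc$ and $w$ has a solution $w'$ such that $(w,w')$ is tame.
\end{itemize}

\begin{definition}
A \emph{switch at $p$} is a map $\beta$ which assigns to every tame $n$-tuple $w$, for every $n$, a type $\beta(w)\in S_n$ such that
\begin{itemize}
\item $\beta(w)$ depends only on $\tp(c,w/M)$;
\item $\beta$ is \emph{coherent}: $\beta(w_{i_1},\dots,w_{i_m})$ is always the corresponding subtype of $\beta(w)$.
\end{itemize}
For a supergroup $H$, we call $\beta$ an \emph{$H$-switch} iff $\beta(w)$ contains the $H$-type of $w$ for all tame $w$. We say that $\beta$ \emph{fixes $Mc$} iff $\beta(b)=\tp(b)$ for all tuples $b$ from $Mc$. In that case the types $\beta(b,w)$, with $b$ from $Mc$, combine to a type over $Mc$, which we denote by $\beta(w/Mc)$.
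\end{definition}

If $H\leq K$, then every $H$-switch is a $K$-switch. A switch is determined by a map from a subset of $\T_{k+1}$ to the finite set $S_k$. So the switches at $p$ form a compact space on which $G_p$ acts continuously, and the $H$-switches form a closed invariant subspace. By Proposition~\ref{orbits} there is $d_0$ such that for every finite $B$ supporting $p$,
\begin{equation}\label{count}
\text{the group }G_B\text{ fixes at most }2^{(|B|+2)^{d_0}}\text{ switches at }p.
\end{equation}

Switches are constructed by the canonization argument of \cite{BPT}.

\begin{lemma}\label{canon}
Let $H$ be a supergroup and $B\subseteq Mc$ finite. For all $n$ and $t\in S_n(B)$ let $Z(t)\subseteq S_n$. Suppose that for every finite $T\subseteq\MM$ there is $h\in\aut(\MM_H)$ such that $\tp(hw)\in Z(\tp(w/B))$ for all tuples $w$ from $T$. Then there is an $H$-switch $\beta$ at $p$ such that $\beta(w)$ depends only on $\tp(w/B)$ and belongs to $Z(\tp(w/B))$.
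\end{lemma}

\begin{proof}
Let $M'\prec\MM$ be countable with $B\subseteq M'$; it is isomorphic to $M$. Consider the coherent maps which assign to each tuple $w$ from $M'$ a type in $Z(\tp(w/B))$ containing the $H$-type of $w$. They form a compact space, which is non-empty by the hypothesis. By (R) one of them is fixed by $\aut(M')_B$, and so it is a function of $\tp(w/B)$. All types over $B$ are realized in $M'$, so this function defines the required switch.
\end{proof}

\subsection{The profile of a supergroup}

Let $p_1,\dots,p_r$ represent the orbits of $G$ on $\T_1$, and let the finite set $A_i$ support $p_i$. Apply Theorem~\ref{profinite} to $M$ with the elements of $A_i$ named, using an exponent $d$ with $(n+|A_i|+2)^{d_0}\leq(n+2)^d$ for all $n\geq 0$, and call the resulting set $A_i'$. We fix a finite set $A\subseteq M$ which contains all $A_i$ and $A'_i$ and which supports a representative of every orbit of $G$ on $\T_1\times\T_1$. All of this is possible by Proposition~\ref{orbits}.

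\begin{definition}
The \emph{profile} of a supergroup $H$ is the set of pairs $(p,\beta)$ such that $p\in\T_1$ is supported by $A$ and $\beta$ is an $H$-switch at $p$ fixed by $G_A$.
\end{definition}

By Proposition~\ref{orbits} and \eqref{count}, there are only finitely many profiles.

\begin{proposition}\label{local}
Let $H\leq K$ be supergroups with the same profile, and let $c$ realize $p\in\T_1$.
\begin{enumerate}
\item If $c'$ realizes $p'\in\T_1$ and has the same $K$-type over $M$ as $c$, then it has the same $H$-type over $M$ as $c$.
\item Every $K$-imaginary in $\dcl_H(Mc)$ belongs to $\acl_K(Mc)$.
\item Every $K$-imaginary in $\dcl_H(Mc)$ belongs to $\dcl_K(Mc)$.
\item Every $K$-imaginary in $\dcl_H(\emptyset)$ belongs to $\dcl_K(\emptyset)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1) we may assume, after applying an element of $G$, that $A$ supports $p$ and $p'$. Consider the $K$-switches $\beta$ at $p$ such that $\beta(a,c)=\tp(a,c')$ for all tuples $a$ from $M$. They form a closed $G_A$-invariant set. Some automorphism of $\MM_K$ fixes $M$ pointwise and sends $c$ to $c'$, so by Lemma~\ref{canon} any finitely many of these conditions can be met. Hence the set is non-empty, and by (R) it contains a switch fixed by $G_A$. As the profiles agree, this is an $H$-switch, which proves (1).

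For the other items we may assume that $p=p_i$ for some $i$. Every $g\in G_p$ extends to an automorphism of $\MM$ fixing $c$. In this way $G_p$ acts on $\dcl_G(Mc)$, with open stabilizers.

For (2), let $E_\infty$ be the set of $K$-imaginaries in $\dcl_H(Mc)\setminus\acl_K(Mc)$. It is $G_p$-invariant. Consider the $K$-switches $\beta$ fixing $Mc$ such that for no tame $w$ do the realizations of $\beta(w/Mc)$ represent an element of $E_\infty$. They form a closed $G_p$-invariant set.

To see that this set is non-empty, take $e_1,\dots,e_m\in E_\infty$ and any finite $B\subseteq Mc$ over which they are $H$-definable. Their orbits under $\aut(\MM_K)_B$ are infinite. So by (S), for every finite $T\subseteq\MM$ there is $h\in\aut(\MM_K)_B$ such that no tuple from $h(T)$ represents any $e_l$. Whether a tuple represents $e_l$ is decided by its type over $B$. Hence Lemma~\ref{canon} yields a $K$-switch meeting the conditions which concern $B$ and $e_1,\dots,e_m$, and compactness applies.

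By (R) and the equality of the profiles, the set contains an $H$-switch $\beta$. If there were some $e\in E_\infty$, then by (T) it would have a tame representative $w$. The type $\beta(w/Mc)$ contains the $H$-type of $w$ over $Mc$, so its realizations represent $e$, a contradiction.

For (3), put $E=\acl_K(Mc)$. Let $\Lambda$ be the profinite group of permutations of $E$ induced by the automorphisms of $\MM_K$ which fix $Mc$ pointwise. Let $\Delta\leq\Lambda$ be the pointwise stabilizer of $E\cap\dcl_H(Mc)$. In view of (2) we have to show that $\Delta=\Lambda$. By \eqref{rigid} we have $E\subseteq\dcl_G(Mc)$. So $G_p$ acts on $E$ with open stabilizers, and hence continuously on $\Lambda$ by conjugation. The subgroup $\Delta$ is closed and invariant.

For $\lambda\in\Lambda$ let $Y_\lambda$ be the set of $K$-switches $\beta$ fixing $Mc$ with the following property: whenever a tame $w$ represents some $e\in E$, the realizations of $\beta(w/Mc)$ represent $\lambda e$. These sets are closed, they are pairwise disjoint by (T), and $gY_\lambda=Y_{g\lambda g^{-1}}$ for $g\in G_p$.

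They are also non-empty. Indeed, take $e_1,\dots,e_m\in E$ and any finite $B\subseteq Mc$ with $e_l\in\acl_K(B)$ for all $l$. By \eqref{rigid}, whether a tuple represents $e_l$ or $\lambda e_l$ is decided by its type over $B$. So Lemma~\ref{canon}, applied with an automorphism inducing $\lambda$, yields a $K$-switch meeting the conditions which concern $B$ and $e_1,\dots,e_m$. Again compactness applies.

By (R), an open subgroup of $G_p$ which fixes $\lambda$ also fixes a point of $Y_\lambda$. Thus \eqref{count} shows that the action of $G_{A_i}$ on $\Lambda$ satisfies the hypothesis of Theorem~\ref{profinite}. If $\Delta\neq\Lambda$, then by the choice of $A$ the group $G_A$ fixes some $\lambda\notin\Delta$, and hence some $\beta\in Y_\lambda$. As the profiles agree, $\beta$ is an $H$-switch. Choose $e\in E\cap\dcl_H(Mc)$ with $\lambda e\neq e$, and a tame representative $w$ of $e$. The realizations of $\beta(w/Mc)$ then represent both $e$ and $\lambda e$, which is absurd.

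Finally, let $e$ be a counterexample to (4). It has a representative in $M$, and the set of its representatives is $H$-definable without parameters. We apply Lemma~\ref{canon} with $B=\emptyset$. If the orbit of $e$ under $\aut(\MM_K)$ is infinite, then by (S) we get a $K$-switch none of whose values is the type of a representative of $e$. If the orbit is finite, then it contains some $e'\neq e$, which lies in $\dcl_G(\emptyset)$ by \eqref{rigid}. We then get a $K$-switch which sends the representatives of $e$ to types of representatives of $e'$. In both cases $\beta(w)$ depends only on $\tp(w)$, so the switch is fixed by $G_A$. It is not an $H$-switch, a contradiction.
\end{proof}

\subsection{Comparing two supergroups}

Proposition~\ref{local} speaks about a single new point. Since it allows arbitrary imaginaries, it can be applied to the variables of a relation one after the other.

\begin{theorem}\label{comparable}
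If $H\leq K$ are supergroups with the same profile, then $H=K$.
\end{theorem}

\begin{proof}
We show by induction on $n$ that every subset of $M^n$ which is $H$-definable with parameters is $K$-definable with parameters. For $n=0$ there is nothing to prove.

Let $R\subseteq M\times M^n$ be $H$-definable over a finite set $X$, and let $f(a)=\{b\,|\,(a,b)\in R\}$. By the induction hypothesis every $f(a)$ has an open stabilizer in $K$. The map $f$ commutes with $H_X$, so its values lie in finitely many orbits of $K$. We may therefore regard $f$ as a map into a sort of $K$-imaginaries which is $H$-definable over $X$.

Suppose that $R$ is not $K$-definable with parameters. Then for every finite $B$ with $X\subseteq B\subseteq M$ the set
$$D_B=\{(a,a')\in M^2\;|\;ha=a'\text{ and }hf(a)\neq f(a')\text{ for some }h\in K_B\}$$
is non-empty. It is definable over $B$, it decreases as $B$ grows, and $gD_B=D_{gB}$ for $g\in G_X$. So the types containing all $D_B$ form a non-empty closed $G_X$-invariant subset of $S_2(M)$. By Lemma~\ref{basic}(1) one of them is definable; let $(c,c')$ realize it.

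The elements $c$ and $c'$ have the same $K$-type over $M$, and hence the same $H$-type over $M$ by Proposition~\ref{local}(1). By Proposition~\ref{local}(3) there is a finite $B$ with $X\subseteq B\subseteq M$ and $f(c)\in\dcl_K(B\cup\{c\})$. Let $(a,a')\in M^2$ have the same type over $B$ as $(c,c')$. Take $h\in K_B$ witnessing $(a,a')\in D_B$, and $u\in H_B$ with $ua=a'$. Then $uf(a)=f(a')\neq hf(a)$. So $u^{-1}h\in K$ fixes $B\cup\{a\}$ and moves $f(a)$, contrary to $f(a)\in\dcl_K(B\cup\{a\})$. This completes the induction.

In particular, every $H$-invariant relation has an open stabilizer in $K$, and so it is coded by a $K$-imaginary in $\dcl_H(\emptyset)$. By Proposition~\ref{local}(4) the relation is $K$-invariant. Since $H$ is closed, $H=K$.
\end{proof}

\section{Reducts}\label{sect:reducts}

Theorem~\ref{comparable} bounds the length of chains of supergroups. To deal with incomparable groups we pass to their intersection, and for this we need a normalization. Call a supergroup $H$ \emph{reduced} iff the image of every $H$-elementary map $M\to M$ contains a copy of every finite substructure of $M$.

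\begin{lemma}\label{meet}
Let $H_1$ and $H_2$ be supergroups, and let $H_1$ be reduced. Then every map $M\to M$ which is both $H_1$-elementary and $H_2$-elementary is $(H_1\cap H_2)$-elementary.
\end{lemma}

\begin{proof}
These maps form a monoid containing $G$. For tuples, write $a\to a'$ iff some element of the monoid sends $a$ to $a'$. Call $a$ \emph{recurrent} iff $a\to a'$ implies $a'\to a$. Recurrence is preserved by $G$ and passes to subtuples. Since $G$ has finitely many orbits on tuples of each length, every tuple can be sent to a recurrent one.

Let $a$ be any tuple. As $H_1$ is reduced, by compactness there is a tuple $b$ such that every $H_1$-elementary image of $b$ contains a copy of $a$. Sending $b$ to a recurrent tuple, we see that $a$ is recurrent. So the relation $\to$ is symmetric, and hence it is a back-and-forth system. Thus if $a\to a'$, then $a$ is sent to $a'$ by a permutation which preserves $H_1$-types and $H_2$-types, that is, by an element of $H_1\cap H_2$.
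\end{proof}

\begin{proposition}\label{reduced}
Reduced supergroups with the same profile are equal. In particular, there are only finitely many reduced supergroups.
\end{proposition}

\begin{proof}
Let $H_1$ and $H_2$ be reduced with the same profile, and put $H=H_1\cap H_2$. Let $(p,\beta)$ belong to the common profile, and let $w$ be tame. Using (T) repeatedly, we extend $w$ to a countable $M'\prec\MM$ all of whose finite tuples are tame. Since $\beta$ is coherent and $M$ is $\omega$-saturated, there is a map $f\colon M'\to M$ with $\tp(fv)=\beta(v)$ for all tuples $v$ from $M'$. It is $H_1$-elementary and $H_2$-elementary. As $M'\cong M$, Lemma~\ref{meet} shows that it is $H$-elementary.

So $\beta$ is an $H$-switch, and $H$ has the same profile as $H_1$ and $H_2$. Theorem~\ref{comparable} gives $H_1=H=H_2$.
\end{proof}

The remaining supergroups come from smaller structures. The construction is that of Mottet and Pinsker \cite{MP} for range-rigid functions.

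\begin{theorem}\label{finite}
There are only finitely many supergroups.
\end{theorem}

\begin{proof}
We keep the language fixed and use induction on $|S_k|$. By Proposition~\ref{reduced} it suffices to count the supergroups $H$ which are not reduced.

For such an $H$, Lemma~\ref{canon} with $B=\emptyset$ gives a coherent map $\gamma$, sending $S_n$ to $S_n$ for all $n$, which preserves $H$-types and is not surjective. A coherent map of this kind is determined by its restriction to $S_k$, so there are finitely many of them. Replacing $\gamma$ by a power, we may assume that it is idempotent. It is not the identity, so its image omits an element of $S_k$. We fix $\gamma$ and show that it preserves $H$-types for only finitely many $H$.

For a finite structure $C$ in the age of $M$, let $\gamma C$ be the structure on the same set obtained by applying $\gamma$ to the type of an enumeration of $C$. This makes sense because $\gamma$ preserves equalities and inequalities. We have $\gamma\gamma C=\gamma C$, and every embedding $C\to C'$ is an embedding $\gamma C\to\gamma C'$. So the class of all $C$ with $\gamma C=C$ is hereditary and has arbitrarily large members. It inherits joint embedding, amalgamation and the Ramsey property: apply $\gamma$ to a witness from the age of $M$. Its Fra\"iss\'e limit $M_\gamma$ can be taken to be a substructure of $M$, and it is NIP by quantifier elimination. It has fewer $k$-types than $M$, so the induction hypothesis applies to it.

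Suppose that $\gamma$ preserves $H$-types, and let $H_\gamma$ be the group of permutations of $M_\gamma$ which preserve $H$-types. It is closed and contains $\aut(M_\gamma)$. Let $a$ be a tuple from $M_\gamma$ and let $b\in M$. The type $\gamma(\tp(a,b))$ extends $\tp(a)$, so it is realized by $(a,b')$ for some $b'\in M_\gamma$, and $(a,b')$ has the same $H$-type as $(a,b)$. By back-and-forth, two tuples from $M_\gamma$ lie in the same orbit of $H_\gamma$ iff they have the same $H$-type. Moreover, $t,t'\in S_n$ contain the same $H$-type iff $\gamma(t)$ and $\gamma(t')$ do. Hence $H_\gamma$ determines $H$, and there are finitely many possibilities for $H_\gamma$.
\end{proof}

Theorem~\ref{main} consists of Theorem~\ref{finite} and the following consequence; for finite structures it is trivial.

\begin{corollary}
Every structure $N$ which is interpretable in $M$ with parameters has only finitely many reducts.
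\end{corollary}

\begin{proof}
After naming the parameters, we may assume that the domain of $N$ is the quotient of a $G$-invariant set $D\subseteq M^n$ by a $G$-invariant equivalence relation, and that $G$ acts on $N$ by automorphisms. Let $M^*$ be the structure on $D\times M$ whose relations are the orbits of $G$ on $(D\times M)^k$. Every isomorphism between finite substructures of $M^*$ is induced by an element of $G$. So $M^*$ is finitely homogeneous, and $G$ has dense image in $\aut(M^*)$. The latter group is therefore extremely amenable, which means that $M^*$ is Ramsey \cite{KPT}. Being interpretable in $M$, the structure $M^*$ is NIP.

All fibres of the natural map $M^*\to N$ are countably infinite. For a closed group $H$ with $\aut(N)\leq H\leq\sym(N)$, let $H^*$ be the group of permutations of $M^*$ which permute these fibres and induce an element of $H$ on $N$. Then $H^*$ is closed, contains $\aut(M^*)$, and maps onto $H$. So $H\mapsto H^*$ is injective, and Theorem~\ref{finite} for $M^*$ completes the proof.
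\end{proof}

We used NIP only to make the profile finite. Without it, already Proposition~\ref{orbits} fails. In the random poset, for example, the type of a new point which lies above $n$ given incomparable elements, and is comparable only with what transitivity requires, is definable and needs $n$ parameters. The following case of Thomas' conjecture remains open.

\begin{problem}
Does every finitely homogeneous Ramsey structure with the independence property have only finitely many reducts?
\end{problem}

\end{document}
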